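\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\title[Constant stretch models for surface diffeomorphisms]{Constant stretch models for surface diffeomorphisms with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a $C^\infty$ diffeomorphism of a closed orientable surface with topological entropy $\log\lambda>0$ and a unique measure of maximal entropy $\mu$; for instance, $f$ may be any transitive $C^\infty$ diffeomorphism with positive entropy. We construct a H\"older continuous monotone semi-conjugacy, injective $\mu$-almost everywhere, from $f$ to a homeomorphism $F$ of a compact geodesic space. The maps $F^{\pm1}$ are $\lambda$-Lipschitz, and $F$ multiplies unstable lengths by exactly $\lambda$ and stable lengths by exactly $\lambda^{-1}$. Almost everywhere, $F$ is the linear map $\mathrm{diag}(\lambda,\lambda^{-1})$ in almost isometric planar charts. This is a two-dimensional version of the constant slope theorem of Parry and Milnor--Thurston.
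\end{abstract}

\maketitle
\tableofcontents

\addtocounter{part}{-1}
\part{Introduction and statement of results}
\addtocounter{section}{1}

\subsection{Results}
In this paper $M$ is a closed connected orientable surface, and $f:M\to M$ is a $C^\infty$ diffeomorphism with topological entropy $h>0$. We put $\lambda:=e^h$.

Parry \cite{Par} (in the transitive case) and Milnor and Thurston \cite{MT} proved that a piecewise monotone interval map with entropy $\log\lambda>0$ is monotonically semi-conjugate to a map with slopes $\pm\lambda$. On surfaces the role of constant slope is played by pseudo-Anosov maps. But Thurston's theory \cite{Th} assigns a model only to the isotopy class of $f$, and so it misses the entropy which that class does not force. De Carvalho \cite{dC} proposed that collapsing the part of a smooth surface diffeomorphism which carries no entropy should produce a map of pseudo-Anosov type. A topological quotient was built in \cite{dCP}. The problem that remained is to find a quotient with the {\em geometry} of a pseudo-Anosov map, with stretch factor $e^h$. We solve it for maps with one measure of maximal entropy.

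\begin{thm}\label{main}
Suppose $f$ has exactly one measure of maximal entropy $\mu$. There are a compact geodesic metric space $(X,d)$, a homeomorphism $F:X\to X$, and a H\"older continuous surjection $\pi:M\to X$ with connected fibres, such that $\pi\circ f=F\circ\pi$ and the following holds.
\begin{enumerate}
\item $F$ and $F^{-1}$ are $\lambda$-Lipschitz.
\item $\pi^{-1}(\pi(x))=\{x\}$ for $\mu$-a.e.\ $x$. In particular $h_{top}(F)=h$.
\item For $\mu$-a.e.\ $x$, $\pi$ maps every compact arc of $W^u(x)$ (resp.\ $W^s(x)$) to a curve of finite length, and $F$ multiplies this length by $\lambda$ (resp.\ $\lambda^{-1}$). The length is positive if the arc contains $x$.
\item Give $\R^2$ the norm $|\xi|+|\eta|$. For every $\e>0$, $\pi_*\mu$-almost all of $X$ is covered by countably many compact sets $K$ which admit $(1+\e)$-bi-Lipschitz embeddings $\Phi:K\to\R^2$ and $\Phi':F(K)\to\R^2$ such that
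$$\Phi'\circ F\circ\Phi^{-1}(\xi,\eta)=(\lambda\xi,\lambda^{-1}\eta),$$
and such that $\Phi$ sends $\pi_*\mu|_K$ to an absolutely continuous measure.
\end{enumerate}
\end{thm}

\noindent
The hypothesis holds whenever $f$ is topologically transitive \cite{BCS1}. It also holds for the standard map with any large parameter \cite{Ob}, and for its small $C^\infty$ perturbations \cite{BLT}. Homoclinic tangencies, elliptic islands and infinitely many sinks are all allowed.

When $f$ has several measures of maximal entropy, we obtain the invariant transverse measures described below, but we do not prove that they define a continuous semi-conjugacy. We also do not claim that $X$ is a surface, or that it equals the quotient of \cite{dCP}.

\subsection{Transverse measures}\label{s.trans}
The distance on $X$ measures how many stable and unstable leaves one has to cross in order to travel between two points. A {\em path} is a continuous map $\gamma:[0,1]\to M$.

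\begin{thm}\label{trans}
Let $\mu$ be an ergodic measure of maximal entropy. One can attach to every path $\gamma$ two non-atomic Borel measures $L^+_\gamma,L^-_\gamma$ on $[0,1]$, compatibly with restriction and reparametrization, so that their total masses $L^\pm(\gamma)\in[0,\infty]$ have the following properties.
\begin{enumerate}
\item $L^+_{f\circ\gamma}=\lambda L^+_\gamma$ and $L^-_{f\circ\gamma}=\lambda^{-1}L^-_\gamma$.
\item For $\mu$-a.e.\ $x$, every compact arc $J\subset W^u(x)$ has $L^-(J)=0$ and $L^+(J)<\infty$. The same holds for $W^s(x)$ with the signs exchanged.
\item If $\mu$ is the only measure of maximal entropy, then there are $C,\beta>0$ such that any $x,y\in M$ are joined by a path with $L^+(\gamma)+L^-(\gamma)\leq C\dist(x,y)^\beta$.
\end{enumerate}
\end{thm}

Here is how this gives $X$ and $F$. Call $L^+(\gamma)+L^-(\gamma)$ the {\em cost} of $\gamma$, and let
\begin{equation}\label{defd}
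d(x,y):=\inf\{L^+(\gamma)+L^-(\gamma):\gamma\text{ joins $x$ to $y$}\}.
\end{equation}
By (3), $d$ is a H\"older continuous pseudo-metric on $M$. Let $\pi:M\to X$ be the quotient which identifies points at distance zero. The length of $\pi\circ\gamma$ is at most the cost of $\gamma$. So $X$ is a compact length space, and therefore a geodesic space. By (1), $f^{\pm1}$ induce $\lambda$-Lipschitz maps $F^{\pm1}$ of $X$.

If $d(x,y)=0$, take paths from $x$ to $y$ whose costs tend to zero. A Hausdorff limit of their images is a continuum containing $x$ and $y$ on which $d(x,\cdot)$ vanishes. Thus the fibres of $\pi$ are connected. What is left of Theorem \ref{main} is (2)--(4). These require lower bounds for $d$, which are proved in Part 3.

\subsection{Comparison to other results in the literature}\

{\em Quotients of surface maps.} De Carvalho and Paternain \cite{dCP} showed that every $C^{1+\alpha}$ surface diffeomorphism factors onto a homeomorphism for which every non-trivial continuum carries entropy. Their result needs less smoothness and no uniqueness, but it is purely topological. Pseudo-Anosov structures with infinitely many singularities were constructed from unimodal maps in \cite{dCH} and \cite{BdCH}. To our knowledge, such a geometry was previously available only in the presence of uniform hyperbolicity or of an explicit one-dimensional model.

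{\em Invariant measures on leaves.} Measures on leaves which are scaled by $e^{\pm h}$ go back to Margulis \cite{Mar}, and to Ruelle and Sullivan \cite{RS}. Ben Ovadia \cite{BO} built invariant leaf measures from countable Markov codings. We must measure arbitrary paths, and count all their crossings with typical leaves, including those which the coding does not see. The difficulty is to prove that the result is finite.

{\em Growth of length.} Yomdin \cite{Y} proved that the length of a smooth curve grows at most like $e^{(h+o(1))n}$; see \cite{Za} for a recent formula of this kind in finite smoothness. We need the bound $Ce^{hn}$, with no loss in the exponent, and we prove it on average over local stable manifolds. Bounds of this precision for periodic points appear in \cite{Sar} and \cite{LT}.

{\em Reparametrizations.} Lemma \ref{cut} is a form of Burguet's reparametrization lemma for curves \cite{Bur}. Trees with red and blue nodes are used in \cite{BOB} and \cite{BLT}. The principle that orbits which avoid good hyperbolic behaviour have small entropy underlies the strong positive recurrence theorems of \cite{BCS2} and \cite{BLY}.

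\subsection{Overview of the construction}
The starting point is the main idea of Sarig's paper \cite{Sar}: chains of Pesin charts lead to a countable Markov partition which loses no entropy. Katok's horseshoes would give measures on leaves that scale by a number slightly smaller than $\lambda$, and these cannot be summed over an entire leaf. With Sarig's partition the factor is exactly $\lambda$.

In Part 1 we show that the $n$-th iterate of a local unstable manifold meets a local stable manifold $O(\lambda^n)$ times on average. If there were more intersections, we could copy them along all the loops of the Markov graph, and produce a curve that grows faster than Yomdin's theorem permits. This estimate leads to $L^\pm$.

In Part 2 we cut the backward iterates of a local stable manifold into nearly straight pieces. The pieces which cross many unstable manifolds are counted by Part 1. The remaining pieces multiply at a rate smaller than $\lambda$. It follows that the weighted length of the stable lamination in a ball of radius $\rho$ is $O(\rho^{1+\beta})$. Random polygonal paths then prove Theorem \ref{trans}(3).

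In Part 3 we show that near a typical point no path is cheaper, to first order, than the obvious one. The appendix proves the reparametrization lemma.

\subsection{Notational conventions}
We embed $M$ in a Euclidean space and use the induced Riemannian metric, with distance $\dist$. We put $\kappa:=\log\max\{\|Df\|,\|Df^{-1}\|\}$, so that $h\leq 2\kappa$. Arcs are non-degenerate. The letter $C$ denotes constants which may change from line to line. Counting functions of Borel relations are universally measurable, and all measures are completed.

We use the following facts from Pesin theory \cite{BP}. Let $\nu$ be an ergodic measure with positive entropy. For $\nu$-a.e.\ $x$, the stable manifold $W^s(x)$ is an injectively immersed $C^\infty$ line, and the lengths of the forward iterates of its compact arcs tend to zero. Two such manifolds, possibly for different measures, are disjoint or equal as immersed curves. The same holds for $W^u$. A {\em typical} point is a point of an invariant set of full $\mu$-measure, which we may shrink countably many times.

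\part{Transverse measures from symbolic dynamics}

In this part $\mu$ is any ergodic measure of maximal entropy.

\section{The Markov partition}
Given a partition $\mathcal R$ of an invariant set, the {\em itinerary} of $x$ is the sequence $(R_n)_{n\in\Z}$ with $f^n(x)\in R_n$. Its {\em future} is $(R_n)_{n\geq0}$ and its {\em past} is $(R_n)_{n\leq0}$.

\begin{thm}[Sarig, Gurevich]\label{sarig}
There is a countable Borel partition $\mathcal R$ of an invariant set of full $\mu$-measure with the following properties.
\begin{enumerate}
\item Points are determined by their itineraries. Under $\mu$, the itinerary is a Markov chain on an irreducible graph, and a path $R_0,\dots,R_n$ of this graph has probability $a(R_0)b(R_n)\lambda^{-n}$. Here $a,b$ are positive left and right $\lambda$-eigenvectors of the adjacency matrix.
\item Each $R\in\mathcal R$ lies in a chart which is a square, at positive distance from its boundary. Through each $x\in R$ pass two curves $V^u(x)$ and $V^s(x)$. They are $C^1$ graphs of slope less than $1/10$ over the horizontal and the vertical side respectively. Two curves of the same type are equal or disjoint.
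\item There are $C_R$ and $\theta<1$ such that for all $k\geq0$, $Df^k$ has norm at most $C_R\theta^k$ along $V^s(x)$, and $Df^{-k}$ has norm at most $C_R\theta^k$ along $V^u(x)$.
\item For $x,y\in R$, $V^u(x)\cap V^s(y)$ is a single point. It belongs to $R$, and has the past of $x$ and the future of $y$.
\end{enumerate}
\end{thm}

The partition is constructed in \cite[\S\S10--12]{Sar}. The curves are the admissible manifolds of a double chart whose set $Z$ contains $R$; see \cite[\S\S4, 6]{Sar}. The coding map of \cite[\S12]{Sar} inverts the itinerary map and preserves entropy \cite[\S13]{Sar}. So the itinerary map sends $\mu$ to a measure of maximal entropy of a countable Markov shift, and (1) is Gurevich's description of such measures \cite{Gu}.

By (1) and (4), two points of $R$ have the same curve $V^s$ if and only if they have the same future, and similarly for $V^u$ and the past. We write $V^s(\omega)$ for a future $\omega$, $V^u(\alpha)$ for a past $\alpha$, and $[\alpha,\omega]$ for their intersection point. For typical $x$, $V^s(x)$ is an arc of $W^s(x)$ and $V^u(x)$ is an arc of $W^u(x)$.

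Define non-atomic $\sigma$-finite measures on futures and pasts by
$$m^+[R_0,\dots,R_n]=\lambda^{-n}b(R_n),\qquad m^-[R_{-n},\dots,R_0]=\lambda^{-n}a(R_{-n}).$$
On each rectangle, $\mu=m^-\times m^+$. The shift $\sigma$ on futures multiplies $m^+$ by $\lambda$ on every cylinder of length two. Hence we can choose a conull set $\Omega^+$ of futures of typical points which is invariant under $\sigma$ and under adding admissible prefixes. For $\omega\in\Omega^+$, let $W^s(\omega)$ be the stable manifold which contains $V^s(\omega)$. Choose $\Omega^-$ in the same way. From now on all futures and pasts are taken from $\Omega^\pm$.

\section{Mean intersection numbers}

\subsection{Plaques}
Fix $R\in\mathcal R$ with $\mu(R)>0$. In its chart, the curves $V^s$ are ordered from left to right, and the curves $V^u$ from bottom to top. Two curves of each type bound a closed disc, which we call a {\em quadrilateral}. A path {\em crosses} a quadrilateral if it lies in it and joins its two stable sides.

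Since $m^\pm$ are non-atomic, there are a quadrilateral $Q$ of arbitrarily small diameter, sets $A^+$ and $A^-$ of futures and pasts in $R$ of positive measure, and $\rho_0>0$, with the following property. The {\em plaques}
$$\ell(\omega):=V^s(\omega)\cap Q\quad(\omega\in A^+),\qquad v(\alpha):=V^u(\alpha)\cap Q\quad(\alpha\in A^-)$$
run through $Q$ at distance at least $\rho_0$ from its stable sides and its unstable sides respectively. Let $\ell^\circ(\omega)$ and $v^\circ(\alpha)$ be the plaques without their endpoints, and let $R^\circ:=[A^-,A^+]$.

Given a finite non-atomic measure $m$ on $A^+$, define for $y\in Q$
$$\xi(y):=m\{\omega\in A^+:\ell(\omega)\text{ lies to the left of }y\}.$$
This function is continuous, and constant on each curve $V^s$. The map $\omega\mapsto\xi(\ell(\omega))$ sends $m$ to Lebesgue measure on an interval. Call $\omega$ {\em tame} if the level set of $\xi$ which contains $\ell(\omega)$ equals $\ell(\omega)$.

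\begin{lem}\label{tame}
$m$-almost every $\omega$ is tame.
\end{lem}
\begin{proof}
Suppose the level set contains a point $y$ off $\ell(\omega)$, say to its right. The plaques have slope less than $1/10$ over the vertical side. So $\xi\leq\xi(y)$ on an open cone pointing left from $y$, and $\xi\geq\xi(y)$ to the right of $\ell(\omega)$. Hence the level set has non-empty interior. This can happen for only countably many levels.
\end{proof}

The function $\eta$ and tame pasts are defined symmetrically. In Parts 1 and 2 we use the measures $m^+$ and $m^-$ for this purpose.

\subsection{Strips}
A word $w=(R_0,\dots,R_N)$ is called {\em inner}, of length $N$, if it is the itinerary up to time $N$ of a point $x\in R^\circ\cap f^{-N}(R^\circ)$.

\begin{lem}\label{strips}
Suppose $Q$ is small enough. For all large $N$, one can attach to each inner word $w$ of length $N$ a quadrilateral $Q_w$ so that the following holds.
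\begin{enumerate}
\item $Q_w\subset Q$ joins the bottom of $Q$ to its top. The image $Q'_w:=f^N(Q_w)$ is a quadrilateral in $Q$ which joins the stable sides of $Q$. The map $f^N$ sends stable sides to stable sides.
\item For $x$ as above, $Q_w$ contains the stable plaque of $x$, and $Q'_w$ contains the unstable plaque of $f^N(x)$.
\item For fixed $N$, the sets $Q_w$ are pairwise disjoint.
\item The oscillations of $\xi$ on $Q_w$ and of $\eta$ on $Q'_w$ tend to zero as $N\to\infty$, uniformly in $w$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V^s(\omega_0),V^s(\omega_1),V^u(\alpha_0),V^u(\alpha_1)$ bound $Q$. Put $c_{ij}:=[\alpha_i,w\omega_j]$, so that $f^N(c_{ij})=[\alpha_iw,\omega_j]$. Let $Q_w$ and $Q'_w$ be the quadrilaterals with corners $c_{ij}$ and $f^N(c_{ij})$ respectively.

The side of $Q_w$ from $c_{0j}$ to $c_{1j}$ is mapped by $f^N$ to an arc of $W^s(\omega_j)$ of length $O(\theta^N)$ which starts at $f^N(c_{0j})$. For large $N$ this arc lies in $V^s(\omega_j)$, so it is a side of $Q'_w$. In the same way, $f^{-N}$ maps the unstable sides of $Q'_w$ onto those of $Q_w$, and the latter have length $O(\theta^N)$. This gives (4).

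Let $w\omega$ be the future of $x$. The point $[\alpha_0w,\omega]$ lies on an unstable side of $Q'_w$, so $[\alpha_0,w\omega]$ lies on the bottom of $Q_w$. Thus $\ell(w\omega)\subset Q_w$. The bottom of $Q_w$ is short, and $\ell(w\omega)$ is $\rho_0$-far from the stable sides of $Q$. So $Q_w\subset Q$ for large $N$. The argument for $Q'_w$ is symmetric.

By Theorem \ref{sarig}(3), the Jordan curves $f^k(\partial Q_w)$, $0\leq k\leq N$, have length at most $C\diam Q$, where $C$ depends only on $R$. If $Q$ is small, then by uniform continuity $f$ maps the small disc bounded by each of these curves onto the small disc bounded by the next. Hence $f^N(Q_w)=Q'_w$, and (1) and (2) are proved.

Suppose $Q_w$ meets $Q_{w'}$. Then their bottoms meet, so a bottom corner of one of them, say of $Q_{w'}$, lies on the bottom of the other. Its image under $f^N$ belongs to $V^u(\alpha_0w')\cap V^u(\alpha_0w)$. Therefore $w=w'$.
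\end{proof}

We fix such a $Q$ for the rest of the paper.

\subsection{The intersection bound}
\begin{prop}\label{inter}
There is $C$ such that for all $n\geq0$,
$$\int_{A^-}\int_{A^+}\#\bigl(f^n(v^\circ(\alpha))\cap\ell^\circ(\omega)\bigr)\,dm^+(\omega)\,dm^-(\alpha)\leq C\lambda^n.$$
\end{prop}
\begin{proof}
Fix $n$, and call the integrand $k(\alpha,\omega)$. Let $w^-,w^+$ be inner words of large lengths $N,N'$. Let $c(w^-,w^+)$ be the largest $c$ such that every path which crosses $Q'_{w^-}$ has $c$ disjoint subpaths whose images under $f^n$ cross $Q_{w^+}$.

\step{Step 1.} For fixed $N$ and $N'$, $S:=\sum_{w^-,w^+}c(w^-,w^+)\leq\lambda^{N+n+N'}$.

\step{Proof.} A path which crosses $Q$ has disjoint subpaths crossing each of the $Q_{w^-}$. By Lemma \ref{strips}, it therefore has $S$ disjoint subpaths whose images under $f^{N+n+N'}$ cross $Q$. Start from a smooth curve which crosses $Q$ and repeat $j$ times. The resulting iterate has length at least $C^{-1}S^j$. Yomdin's theorem \cite{Y} says that the exponential growth rate of the length of a $C^\infty$ curve is at most $h$. The claim follows.

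\medskip
For $\omega\in A^+$, let $\mathcal N(\omega)$ be the set of $N'$ such that $f^{N'}[\alpha,\omega]\in R^\circ$ for some $\alpha\in A^-$. For such $N'$, the prefix $w_{N'}(\omega)$ of length $N'$ is inner. By the ergodic theorem, $\mathcal N(\omega)$ has lower density at least $\mu(R^\circ)$ for a.e.\ $\omega$. Define $\mathcal N(\alpha)$ and $w_N(\alpha)$ symmetrically.

\step{Step 2.} For a.e.\ $\alpha$, for a.e.\ $\omega$, and for every finite $k\leq k(\alpha,\omega)$, we have $c(w_N(\alpha),w_{N'}(\omega))\geq k$ for all large $N\in\mathcal N(\alpha)$ and $N'\in\mathcal N(\omega)$.

\step{Proof.} Let $\alpha$ be tame. The function $\xi\circ f^n$ on $v^\circ(\alpha)\cap f^{-n}(\inter Q)$ has only countably many local extreme values. Let $\omega$ be tame and such that $\xi(\ell(\omega))$ is not one of these values. Near each intersection point, $\xi\circ f^n$ takes values both larger and smaller than $\xi(\ell(\omega))$. So there are disjoint compact arcs $J_1,\dots,J_k\subset v^\circ(\alpha)$ such that $f^n(J_i)$ lies in $\inter Q$ and has its endpoints on opposite sides of $\ell(\omega)$.

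By tameness and Lemma \ref{strips}, the strips $Q'_{w_N(\alpha)}$ and $Q_{w_{N'}(\omega)}$ converge to $v(\alpha)$ and $\ell(\omega)$ in the Hausdorff metric. A path which crosses the first strip has, for each $i$, a subpath which runs between the two vertical lines through the endpoints of $J_i$. These subpaths are disjoint. For large $N$ the $i$-th subpath is close to $J_i$, and its endpoints are close to those of $J_i$. So for large $N$ and $N'$, its image under $f^n$ contains a crossing of the second strip.

\step{Step 3.} Conclusion.

\medskip
The cylinders of $w^-$ and $w^+$ have measures $a(R)\lambda^{-N}$ and $b(R)\lambda^{-N'}$. By Step 1,
$$\iint 1_{\mathcal N(\alpha)}(N)\,1_{\mathcal N(\omega)}(N')\,c(w_N(\alpha),w_{N'}(\omega))\,dm^+dm^-\leq a(R)b(R)\lambda^n.$$
Average over all large $N,N'\leq T$ and let $T\to\infty$. Step 2 and Fatou's lemma give $\mu(R^\circ)^2\iint k\,dm^+dm^-\leq a(R)b(R)\lambda^n$.
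\end{proof}

\section{The measures $L^\pm$}\label{s.L}
We use the formalism of transverse measures \cite{Co}. Let $Y:=\Z\times\Omega^+$, and let $dy$ be the measure which equals $\lambda^{-n}m^+$ on $\{n\}\times\Omega^+$. Write $(n,\omega)\approx(n',\omega')$ if $\sigma^{j-n}\omega=\sigma^{j-n'}\omega'$ for all large $j$. This countable equivalence relation is generated by the maps $(n,\omega)\mapsto(n+1,\sigma\omega)$ restricted to cylinders, and these maps preserve $dy$. The leaf $W(n,\omega):=f^{-n}(W^s(\omega))$ depends only on the class of $(n,\omega)$.

For a non-negative Borel function $\psi$ on $\{(x,y):y\in Y,\ x\in W(y)\}$, extended by zero to $M\times Y$, put
$$\bar\psi(x,y):=\sum_{y'\approx y}\psi(x,y'),\qquad I(\psi,\gamma):=\int_Y\sum_{t\in[0,1]}\psi(\gamma(t),y)\,dy.$$
Since $\approx$ preserves $dy$, we may exchange $y$ and $y'$ under the integral. Thus
\begin{equation}\label{mt}
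I(\psi\bar\phi,\gamma)=I(\phi\bar\psi,\gamma)\quad\text{for all }\phi,\psi.
\end{equation}
Call $\phi$ a {\em weight} if for a.e.\ $y$ we have $\bar\phi(x,y)=1$ for all $x\in W(y)$.

Let $\ell'(\omega)$ be the compact arc obtained from $\ell(\omega)$ by removing a piece of length $\rho_0/2$ at each end. Given $A\subset A^+$ of positive measure, let $\psi_N^A(x,(n,\omega))$ be $1$ if $n=N$, $\omega\in A$ and $f^N(x)\in\ell'(\omega)$, and $0$ otherwise. Plaques are disjoint, so $\bar\psi^A_N\leq1$.

\begin{lem}\label{freq}
For a.e.\ $y$ and all $x\in W(y)$, the set of $N\geq0$ with $\bar\psi^A_N(x,y)=1$ has lower density at least $\mu([A^-,A])$.
\end{lem}
\begin{proof}
Let $y=(n,\omega)$, and let $z$ be a typical point with future $\omega$. The times $N$ with $f^{N-n}(z)\in[A^-,A]$ have density $\mu([A^-,A])$. The stable arc from $f^N(x)$ to $f^{N-n}(z)$ has length tending to zero. So at all large such times, $f^N(x)\in\ell'(\sigma^{N-n}\omega)$.
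\end{proof}

Let $\phi(x,y):=\psi_N^{A^+}(x,y)$, where $N\geq0$ is the first time with $\bar\psi^{A^+}_N(x,y)=1$. By the lemma, $\phi$ is a weight.

\begin{defi}
For a Borel set $E\subset[0,1]$, $L^+_\gamma(E):=\int_Y\sum_{t\in E}\phi(\gamma(t),y)\,dy$. The measure $L^-_\gamma$ is defined in the same way, using $f^{-1}$ and pasts.
\end{defi}

By \eqref{mt}, which also holds with the sums restricted to $t\in E$, every weight gives the same measure. Lemma \ref{freq}, \eqref{mt} and Fatou's lemma give
\begin{equation}\label{upper}
L^+(\gamma)\leq\frac1{\mu([A^-,A])}\liminf_{T\to\infty}\frac1T\sum_{N<T}\lambda^{-N}\int_A\#\{t:f^N\gamma(t)\in\ell'(\omega)\}\,dm^+(\omega).
\end{equation}

\begin{proof}[Proof of Theorem \ref{trans}(1),(2)]
The function $(x,(n,\omega))\mapsto\phi(f(x),(n-1,\omega))$ is a weight. Computing $L^+_\gamma$ with it gives $L^+_\gamma=\lambda^{-1}L^+_{f\circ\gamma}$.

A point lies on at most one plaque, and a typical stable manifold meets only countably many plaques. Since $m^+$ is non-atomic, the definition of $\phi$ shows that $L^+_\gamma$ has no atoms, and that it vanishes on arcs of typical stable manifolds.

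By \eqref{upper}, Fatou's lemma and Proposition \ref{inter},
\begin{equation}\label{finite}
\int_{A^-}L^+(v^\circ(\alpha))\,dm^-(\alpha)<\infty.
\end{equation}
If $x$ is typical and $J\subset W^u(x)$ is a compact arc, then $f^{-N}(J)\subset v^\circ(\alpha)$ for a large $N$ with $f^{-N}(x)\in R^\circ$, where $\alpha$ is the past of $f^{-N}(x)$. So $L^+(J)<\infty$. The statements for $L^-$ are symmetric.
\end{proof}

\part{The stable lamination has finite mass}

From now on $\mu$ is the only measure of maximal entropy. The aim of this part is the following estimate.

\begin{prop}\label{mass}
Let $\beta:=h/(2\kappa)$. There are $C$ and a set $A\subset A^+$ of positive measure such that for every ball $B$ of radius $\rho\leq1$,
$$\limsup_{N\to\infty}\lambda^{-N}\int_A\len\bigl(f^{-N}(\ell'(\omega))\cap B\bigr)\,dm^+(\omega)\leq C\rho^{1+\beta}.$$
\end{prop}

\section{Subdividing stable curves}

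\subsection{Measures with large entropy}
Two ergodic measures $\nu_1,\nu_2$ with positive entropy are {\em homoclinically related} if $W^u(x_1)$ meets $W^s(x_2)$ transversally for all $(x_1,x_2)$ in a product of sets of positive measure, and likewise with the indices exchanged. We use the following results from \cite[\S\S2, 6]{BCS1}.
\begin{itemize}
\item This is an equivalence relation. For every $c>0$, the ergodic measures with entropy larger than $c$ lie in finitely many classes.
\item Each class is that of a hyperbolic periodic orbit $\mathcal O$. An ergodic measure with positive entropy is in the class if and only if it is carried by the compact homoclinic class of $\mathcal O$.
\item (Inclination lemma.) For $\nu$-a.e.\ $z$, every compact arc of $W^u(z)$ is a $C^1$ limit of arcs contained in forward iterates of any curve which meets $W^s(z)$ transversally.
\end{itemize}
We also use Newhouse's theorem \cite{N} that entropy is an upper semi-continuous function of the measure for $C^\infty$ maps.

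\begin{lem}\label{gap}
There is $h_1\in(0,h)$ such that every ergodic measure with entropy larger than $h_1$ is homoclinically related to $\mu$.
\end{lem}
\begin{proof}
Otherwise there are ergodic measures $\nu_k$ with entropy tending to $h$, all in the class of one orbit $\mathcal O$, and not related to $\mu$. By upper semi-continuity and uniqueness, $\nu_k\to\mu$. So $\mu$ is carried by the homoclinic class of $\mathcal O$, a contradiction.
\end{proof}

We fix
$$s:=\frac h{4\kappa}\leq\frac12,\qquad\delta:=\frac{s(h-h_1)}6\leq\frac h{12}.$$
It is important that these numbers are chosen before the parameters of the subdivision.

\subsection{The tree}
Let $r\geq2$ and $p\geq1$ be integers, and put $g:=f^{-p}$ and $\Lambda:=e^{\kappa p}$. For an interval $I$, let $3I$ be the concentric interval of three times the length.

\begin{defi}
An interval $I$ is {\em regular} for an immersed curve $\gamma:3I\to M$ if
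$$|I|^{j-1}\sup_{3I}|\gamma^{(j)}|\leq10^{-2}\inf_{3I}|\gamma'|\qquad(2\leq j\leq r),$$
where derivatives are taken in the ambient Euclidean space.
\end{defi}

Subintervals of regular intervals are regular. If $I$ is regular, then $\gamma'$ varies on $3I$ by at most $3\%$ of its norm. In particular, the points of $\gamma(I)$ in a ball of radius $\rho$ lie in a subarc of length at most $3\rho$.

\begin{lem}\label{cut}
There is $C_r$, independent of $p$, such that the following holds if $\Lambda\geq2$ and $\e$ is small enough. If $I$ is regular for $\gamma$ and $\len\gamma(I)\leq\e$, then $I$ can be cut into at most $K:=C_r\Lambda^{2/(r-1)}\log\Lambda$ intervals which are regular for $g\circ\gamma$.
\end{lem}

\noindent
The proof is in the appendix. We choose $r$ large, and then $p$ large, so that
\begin{equation}\label{K}
8K\leq e^{\delta p}.
\end{equation}
Then we fix $\e$ as in the lemma.

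Parametrize $V^s(\omega)$ as a graph, call this $C^\infty$ curve $\gamma_0$, and let $\gamma_n:=g^n\circ\gamma_0$. Cut the parameter interval of $\ell'(\omega)$ into $N_1$ equal parts $I$. If $N_1$ is large, each $I$ is regular for $\gamma_0$, $\len\gamma_0(I)\leq\e$, and $\gamma_0(3I)\subset\ell^\circ(\omega)$. Fix $N_1$ such that this holds on a set $A\subset A^+$ of positive measure.

For $\omega\in A$, these intervals are the {\em nodes of depth $0$}. Given a node $I$ of depth $n$, apply Lemma \ref{cut} to $\gamma_n$, and let $J$ be one of the resulting intervals.
\begin{itemize}
\item If $\len\gamma_{n+1}(J)\leq\e$, then $J$ is a {\em blue} child of $I$.
\item Otherwise we cut $J$ into intervals whose images under $\gamma_{n+1}$ have lengths in $(\e/2,\e]$. These are {\em red} children of $I$.
\end{itemize}
The {\em arc} of a node $I$ of depth $n$ is $\gamma_n(I)$, and its {\em enlarged arc} is $\gamma_n(3I)$. The arcs of depth $n$ partition $g^n(\ell'(\omega))$, and the enlarged arcs lie in $g^n(\ell^\circ(\omega))$. Comparing lengths, we obtain:
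\begin{enumerate}
\item[(T1)] A node has at most $K$ blue children and at most $2\Lambda$ red children.
\item[(T2)] A node has at most $8K$ children whose arcs meet a given ball of radius $\e$.
\item[(T3)] A point belongs to at most $15$ enlarged red arcs of a given depth.
\end{enumerate}

\section{Counting nodes}

\subsection{Controlled open sets}
An {\em $\e$-arc at $y$} is a $C^2$ arc which is contained in the stable manifold of a typical point, has curvature at most $1/\e$, and extends for length at least $\e/3$ on both sides of $y$. The enlarged arc of a red node is an $\e$-arc at every point of the arc of that node.

\begin{defi}
An open set $O$ is {\em controlled} if there are $t\geq0$ and $c>0$ such that every $\e$-arc at a point of $O$ meets $f^t(v^\circ(\alpha))$ for all $\alpha$ in a subset of $A^-$ of measure at least $c$.
\end{defi}

\begin{lem}\label{control}
If $\nu$ is ergodic with entropy larger than $h_1$, then $\nu$-a.e.\ $z$ has a controlled neighbourhood.
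\end{lem}
\begin{proof}
As $y\to z$, the tangent lines at $y$ of the $\e$-arcs at $y$ converge uniformly to $T_zW^s(z)$. Otherwise, by the Arzel\`a--Ascoli theorem, some $\e$-arc would meet $W^s(z)$ transversally, and two stable manifolds cannot do this.

Take coordinates at $z$ whose horizontal and vertical axes are tangent to $W^u(z)$ and $W^s(z)$. Let $S$ be a square centred at $z$ which is much smaller than $\e$. There is a neighbourhood $O$ of $z$ such that every $\e$-arc at a point of $O$ passes through $S$ from bottom to top. There is also a compact arc $\Delta\subset W^u(z)$ such that every path which is $C^0$-close to $\Delta$ passes through $S$ from left to right. Such a path meets all these $\e$-arcs.

By Lemma \ref{gap} and the inclination lemma, the unstable manifold of a typical point contains a compact arc as close to $\Delta$ as we wish. This arc lies in $f^t(v^\circ(\alpha_0))$ for some $t\geq0$ and some tame $\alpha_0$. By tameness, $v(\alpha)$ is uniformly close to $v(\alpha_0)$ whenever $\eta(v(\alpha))$ is close to $\eta(v(\alpha_0))$. These $\alpha$ form a set of positive measure.
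\end{proof}

\begin{lem}\label{ld}
There is a finite union $O$ of controlled sets with the following property. Every $(n,\e)$-separated set for $g$, whose points $x$ all satisfy $g^i(x)\notin O$ for at least $sn$ values of $i\in[1,n]$, has at most $Ce^{(h-2\delta)pn}$ elements.
\end{lem}
\begin{proof}
The union $O_\infty$ of all controlled sets is an increasing union of finite unions $O_j$. Let $\nu$ be $g$-ergodic with $h_\nu(g)>ph_1$. Then $\frac1p\sum_{i<p}f^i_*\nu$ is $f$-ergodic with entropy larger than $h_1$, so $\nu(O_\infty)=1$ by Lemma \ref{control}. By ergodic decomposition, every $g$-invariant $\nu$ with $\nu(O_\infty)\leq1-s$ satisfies
$$h_\nu(g)\leq p\bigl(h-s(h-h_1)\bigr)=p(h-6\delta).$$
The sets $\{\nu:\nu(O_j)\leq1-s\}$ are compact and decreasing in $j$. By upper semi-continuity there is $j$ such that the entropy is less than $p(h-3\delta)$ on the $j$-th set. Let $O:=O_j$.

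If the bound failed for every $C$, Misiurewicz's construction in the proof of the variational principle \cite[Theorem 8.6]{W} would give a limit $\nu$ of empirical measures with $h_\nu(g)\geq p(h-2\delta)$. Since $O$ is open, $\nu(O)\leq1-s$. This contradicts the choice of $j$.
\end{proof}

\subsection{Good nodes and bad branches}
A node is {\em good} if it is red and its arc meets $O$. A {\em bad branch} of length $n$ from a node $I_0$ is a sequence $I_0\supset I_1\supset\dots\supset I_n$ of successive children in which none of $I_1,\dots,I_n$ is good.

\begin{lem}\label{good}
The number of good nodes of depth $k$ is bounded by a measurable function $G_k(\omega)$ with $\int_AG_k\,dm^+\leq C\lambda^{pk}$.
\end{lem}
\begin{proof}
Let $t_1,\dots,t_q$ be the times attached to the controlled sets whose union is $O$, and let $c$ be the smallest of their constants. For each good node there is $i$ such that its enlarged arc meets $f^{t_i}(v^\circ(\alpha))$ for a set of $\alpha$ of measure at least $c$. By (T3) we may take
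$$G_k(\omega):=\frac{15}c\sum_{i=1}^q\int_{A^-}\#\bigl(f^{t_i+pk}(v^\circ(\alpha))\cap\ell^\circ(\omega)\bigr)\,dm^-(\alpha).$$
Now apply Proposition \ref{inter}.
\end{proof}

\begin{lem}\label{bad}
There are at most $Ce^{(h-\delta)pn}$ bad branches of length $n$ from any node.
\end{lem}
\begin{proof}
By (T1) and \eqref{K}, the number of branches with fewer than $sn$ red nodes is at most
$$2^nK^n(2\Lambda)^{sn}\leq(4K)^ne^{hpn/4}\leq e^{(h-\delta)pn}.$$

For each of the other bad branches, take a parameter in $I_n$, and let $x$ be the corresponding point on the arc of $I_0$. Then $g^i(x)$ lies on the arc of $I_i$. So $g^i(x)\notin O$ whenever $I_i$ is red. By Lemma \ref{ld}, these points $x$ are covered by $Ce^{(h-2\delta)pn}$ Bowen balls of length $n$ and radius $\e$. By (T2), each ball accounts for at most $C(8K)^n\leq Ce^{\delta pn}$ branches.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mass}]
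Put $G_0:=N_1$. Classify the nodes of depth $n$ by the last good node on their branch, or by their ancestor of depth $0$ if there is none. By Lemmas \ref{good} and \ref{bad}, their number is at most
$$H_n(\omega):=C\sum_{k=0}^ne^{(h-\delta)p(n-k)}G_k(\omega),\qquad\text{and}\qquad\int_AH_n\,dm^+\leq C\lambda^{pn}.$$

It is enough to treat $\rho\leq\e$. Let $k$ be the largest integer with $\rho\Lambda^k\leq\e$, and let $n\geq k$. If the arc of a node of depth $n$ meets $B$, then the arc of its ancestor of depth $n-j$ meets $g^{-j}(B)$. For $j\leq k$, the set $g^{-j}(B)$ lies in a ball of radius $\e$. By (T2), at most $(8K)^kH_{n-k}(\omega)$ arcs of depth $n$ meet $B$. Each of them has length at most $3\rho$ in $B$. Therefore
$$\lambda^{-pn}\int_A\len\bigl(g^n(\ell'(\omega))\cap B\bigr)\,dm^+\leq C\rho\,(8K\lambda^{-p})^k\leq C\rho\,e^{-(h-\delta)pk}\leq C\rho^{1+\beta}.$$
This proves the proposition for $N$ divisible by $p$. The other $N$ follow, because $f,\dots,f^{p-1}$ are bi-Lipschitz.
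\end{proof}

\section{Proof of Theorem \ref{trans}(3)}
It is enough to join nearby points, so we work in one chart of a finite atlas. Let $B$ be a disc of radius $\rho$. Choose $z$ and $z'$ independently and uniformly in two subdiscs of radius at least $\rho/4$. The law of the line through them has density at most $C/\rho$ with respect to the invariant measure on lines. By Crofton's formula, the segment $[z,z']$ meets a $C^1$ curve $\Gamma$ in at most $C\rho^{-1}\len(\Gamma\cap B)$ points on average.

Apply this to $\Gamma=f^{-N}(\ell'(\omega))$. By \eqref{upper}, Fatou's lemma and Proposition \ref{mass}, the expectation of $L^+([z,z'])$ is at most $C\rho^\beta$. The same holds for $L^-$, by the same arguments for $f^{-1}$.

Now let $|x-y|=\rho$. Choose independent uniform points $z_0\in B(x,2\rho)$, and $z_i\in B(x,2^{1-i}\rho)$, $z_{-i}\in B(y,2^{1-i}\rho)$ for $i\geq1$. The segments $[z_i,z_{i+1}]$, $i\in\Z$, together with $x$ and $y$, form a path from $y$ to $x$. Since $L^\pm$ have no atoms, its expected cost is at most $C\sum_{i\geq0}(2^{-i}\rho)^\beta\leq C\rho^\beta$. Some choice of the points achieves this bound.\hfill$\Box$

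\part{The geometry of the model}

\section{Lower bounds for the distance}
Let $P:=\bigcup_{\omega\in A^+}\ell^\circ(\omega)$. By \eqref{finite} there is an unstable plaque $v_0$ with $L^+(v_0)<\infty$. For $E\subset A^+$, let $\tilde m^+(E)$ be the $L^+$-measure of $v_0\cap\bigcup_{\omega\in E}\ell^\circ(\omega)$. The measure $\tilde m^+$ is finite and non-atomic. Applying \eqref{mt} to $\psi_0^{A^+}$ shows that $\tilde m^+\geq m^+$.

\begin{lem}\label{holo}
For every path $\gamma$,
$$L^+_\gamma(\gamma^{-1}P)=\int_{A^+}\#\{t:\gamma(t)\in\ell^\circ(\omega)\}\,d\tilde m^+(\omega).$$
\end{lem}
\begin{proof}
Let $q:P\to v_0$ be the projection along plaques. A leaf $W(y)$ contains $x\in P$ if and only if it contains $q(x)$. So the function which equals $\phi(q(x),y)$ for $x\in P$, and $\phi(x,y)$ for $x\notin P$, is a weight. Computing $L^+_\gamma$ with this weight gives the formula.
\end{proof}

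Define $\tilde m^-$ symmetrically. From now on, $\xi$, $\eta$ and tameness refer to $\tilde m^\pm$. By Lemmas \ref{tame} and \ref{holo} and Banach's indicatrix theorem, every path in $\inter Q$ satisfies
\begin{equation}\label{var}
L^+(\gamma)\geq L^+_\gamma(\gamma^{-1}P)=\mathrm{Var}(\xi\circ\gamma),\qquad L^-(\gamma)\geq\mathrm{Var}(\eta\circ\gamma).
\end{equation}

\begin{lem}\label{fibre}
Let $\omega,\alpha$ be tame and $N,k\in\Z$. If $x$ is an isolated point of $f^{-N}(\ell^\circ(\omega))\cap f^k(v^\circ(\alpha))$, then $d(x,M\setminus U)>0$ for every neighbourhood $U$ of $x$.
\end{lem}
\begin{proof}
We may take $U$ to be a closed disc in $f^{-N}(\inter Q)\cap f^k(\inter Q)$ which contains no other point of the intersection. By tameness, the continuous function
$$z\mapsto\lambda^{-N}|\xi(f^Nz)-\xi(f^Nx)|+\lambda^{-k}|\eta(f^{-k}z)-\eta(f^{-k}x)|$$
is positive on $\partial U$. By \eqref{var} and Theorem \ref{trans}(1), its minimum on $\partial U$ is a lower bound for the cost of any path from $x$ which leaves $U$.
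\end{proof}

\section{Proof of Theorem \ref{main}}
The space $X$, the maps $\pi$ and $F$, and part (1) were obtained in \S\ref{s.trans}.

\step{Part (2).} Since $\tilde m^\pm\geq m^\pm$, almost every point of $R^\circ$ has a tame past and a tame future. Lemma \ref{fibre} with $N=k=0$ shows that its fibre is a single point. This property is invariant, so it holds $\mu$-a.e.\ by ergodicity. Hence $\pi_*\mu$ has entropy $h$. A factor cannot have larger entropy, so $h_{top}(F)=h$.

\step{Part (3).} We prove that $\len(\pi J)=L^+(J)$ for every compact arc $J$ in a typical unstable manifold. Finiteness and the factor $\lambda$ then follow from Theorem \ref{trans}, and positivity follows from part (2). Stable arcs are treated symmetrically.

We have $J\subset f^k(v^\circ(\alpha))$ for some $k$ and some tame $\alpha$ with $L^+(v^\circ(\alpha))<\infty$. Since $L^-(J)=0$, the curve $\pi J$ is $1$-Lipschitz when parametrized by $L^+$. Its length is the integral of its metric derivative. So it is enough to show that this derivative is at least $1$ at $L^+$-a.e.\ $x\in J$.

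By the definition of $\phi$, almost every $x\in J$ satisfies $f^N(x)\in\ell^\circ(\omega)$ for some $N\geq0$ and $\omega\in A^+$. By Lemmas \ref{tame} and \ref{holo}, for almost every such $x$ the future $\omega$ is tame and $\ell^\circ(\omega)$ meets $f^{N+k}(v^\circ(\alpha))$ in finitely many points. Lemma \ref{fibre} then shows that all paths from $x$ of sufficiently small cost stay in $f^{-N}(\inter Q)$. Put $\xi_N:=\lambda^{-N}\xi\circ f^N$. By \eqref{var},
$$d(x,x')\geq|\xi_N(x)-\xi_N(x')|\quad\text{whenever $d(x,x')$ is small.}$$
Again by \eqref{var}, the variation measure of $\xi_N$ along $J\cap f^{-N}(\inter Q)$ is the restriction of $L^+$ to $f^{-N}(P)$. So the derivative of $\xi_N$ with respect to $L^+$ has absolute value $1$ almost everywhere on $J\cap f^{-N}(P)$. This proves the claim.

\step{Part (4).} Fix $\e>0$. For a.e.\ $\alpha$, $L^+$ is a finite measure on $v^\circ(\alpha)$. By Lemma \ref{holo}, its restriction to $P$ is the copy of $\tilde m^+$ on this plaque. Apply the Lebesgue density theorem on each such plaque, and symmetrically on stable plaques. For $\mu$-a.e.\ $y\in R^\circ$ we obtain $\rho(y)>0$ with the following property: if $J$ is an arc of length less than $\rho(y)$ from $y$ to a point $y'$, then
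\begin{equation}\label{dens}
\begin{aligned}
L^+(J)&\leq(1+\e)|\xi(y)-\xi(y')|&&\text{if $J$ lies in the unstable plaque of $y$,}\\
L^-(J)&\leq(1+\e)|\eta(y)-\eta(y')|&&\text{if $J$ lies in the stable plaque of $y$.}
\end{aligned}
\end{equation}
Thus almost all of $R^\circ$ is covered by countably many compact sets $K_0$ on which $\rho(\cdot)$ is bounded below and all fibres of $\pi$ are single points.

Fix such a set $K_0$ and $N\in\Z$, and let $\Phi_N(y):=(\lambda^N\xi(y),\lambda^{-N}\eta(y))$. By \eqref{defd} and Theorem \ref{trans}(1), $d(f^Ny,f^Nz)$ is the infimum of $\lambda^NL^+(\gamma)+\lambda^{-N}L^-(\gamma)$ over the paths $\gamma$ from $y$ to $z$. We claim that if $y,z\in K_0$ are close enough, then
$$\|\Phi_N(y)-\Phi_N(z)\|\leq d(f^Ny,f^Nz)\leq(1+\e)\|\Phi_N(y)-\Phi_N(z)\|.$$
For the upper bound, follow the unstable plaque of $y$ and then the stable plaque of $z$, and use \eqref{dens}. For the lower bound, note that $d(f^NK_0,f^N\partial Q)>0$ by compactness, because the fibres over $K_0$ are single points. So nearly optimal paths stay in $\inter Q$, and \eqref{var} applies.

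Cover $K_0$ by finitely many compact subsets $K_1$ so small that the claim holds on them for both $N$ and $N+1$. Let $K:=\pi(f^NK_1)$, and define $\Phi$ on $K$ and $\Phi'$ on $F(K)$ by
$$\Phi\circ\pi\circ f^N=\Phi_N,\qquad\Phi'\circ\pi\circ f^{N+1}=\Phi_{N+1}\qquad\text{on }K_1.$$
These maps are $(1+\e)$-bi-Lipschitz, and $\Phi'\circ F\circ\Phi^{-1}=\mathrm{diag}(\lambda,\lambda^{-1})$. The map $\Phi_N$ sends $\tilde m^-\times\tilde m^+$ to Lebesgue measure on a rectangle, and $\mu\leq\tilde m^-\times\tilde m^+$ on $R^\circ$. This gives the absolute continuity. Finally, the sets $K$ cover almost all of $X$, because $\bigcup_Nf^N(R^\circ)$ has full measure.\hfill$\Box$

\part{Appendix: The reparametrization lemma}

\noindent{\bf Proof of Lemma \ref{cut}} (compare \cite{Bur}). Constants with the subscript $r$ depend only on $r$ and on the dimension of the ambient space. Assume that $|I|=1$, and let $\rho:=\inf_{3I}|\gamma'|\leq\e$.

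Extend $g$ to a tubular neighbourhood of $M$ by composing it with the nearest point projection. Along $M$ the differential of the extension has norm at most $\Lambda$. By the chain rule, $(g\circ\gamma)^{(j)}=Dg\cdot\gamma^{(j)}+O(\rho^2)$ for $1\leq j\leq r$, with a constant which depends on $g$ and $r$. So if $\e$ is small, the function $u:=(g\circ\gamma)'/\rho$ satisfies on $3I$
$$|u|\geq\Lambda^{-1},\qquad|u^{(j)}|\leq2\Lambda\quad(0\leq j\leq r-1).$$

\step{Step 1.} Polynomial approximation.

\medskip
Cut $I$ into $m:=\lceil(10^4\Lambda^2)^{1/(r-1)}\rceil$ equal intervals. Take one of them, and change the variable affinely so that it becomes $J=[-\frac12,\frac12]$. In the new variable, $|u^{(r-1)}|\leq2\Lambda m^{1-r}$. Let $T$ be the Taylor polynomial of $u$ of degree $r-2$ at $0$. On $3J$, the function $u-T$ and its derivatives up to order $r-1$ are bounded by $10\Lambda m^{1-r}\leq10^{-3}\Lambda^{-1}$. In particular $\frac12\Lambda^{-1}\leq|T|\leq3\Lambda$ there.

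\step{Step 2.} Cutting according to the complex zeros.

\medskip
The real polynomial $|T|^2$ has degree at most $2r-4$. It is at least $\frac14\Lambda^{-2}$ on $J$, and its derivative is at most $C_r\Lambda^2$ on the complex disc of radius $2$. So its complex zeros are at distance at least $c_r\Lambda^{-4}$ from $J$. For $t\in J$, let $D(t)$ be the minimum of $1$ and the distance from $t$ to these zeros.

Factoring $|T|^2$ shows that $|T|$ varies by a factor of at most $C_r$ on the interval of radius $D(t)/2$ about $t$. By Markov's inequality, $|T^{(j)}|\leq C_rD(t)^{-j}|T(t)|$ on that interval. Hence there is $c'_r\in(0,\frac1{10})$ such that every interval $I'\subset J$ with $t\in I'$ and $|I'|\leq c'_rD(t)$ satisfies
$$|I'|^j\sup_{3I'}|T^{(j)}|\leq10^{-3}\inf_{3I'}|T|\qquad(1\leq j\leq r-1).$$
By Step 1, the same holds for $u$ with $10^{-2}$ in place of $10^{-3}$. This says that $I'$ is regular for $g\circ\gamma$.

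The function $D$ is $1$-Lipschitz. So $J$ can be cut into at most $1+C_r\int_Jdt/D(t)\leq C_r\log\Lambda$ such intervals. Multiplying by $m$ gives the lemma.\hfill$\Box$

\end{document}
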